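\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\bL}{\mathbb L}
\newcommand{\bB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\bD}{\mathbf D}
\newcommand{\tX}{\widetilde X}
\newcommand{\tF}{\widetilde F}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

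\newtheorem{Th}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[pr]{Definition}
\newtheorem{rem}[pr]{Remark}
\newtheorem{example}[pr]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A reciprocity law for the Hodge--Tate weights of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge--Tate weights of an irreducible geometric Galois representation of a CM field are expected to be symmetric under complex conjugation. We prove this symmetry for all geometrically irreducible $p$-adic local systems of rank two on smooth varieties over a CM field, provided that one $p$-adic $L$-value, which depends only on the field and on $p$, is non-zero. The result is deduced from an unconditional reciprocity law, valid in every rank and over every number field, which ties the Hodge--Tate theory of a local system at the different places above $p$ to the $p$-adic regulators of $K_3$. Its local ingredient is a formula, one embedding at a time, for Pappas's volume of an arbitrary $\Qpb$-local system on a proper curve in terms of the Sen operator.
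\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field and let $\Sigma$ be the set of its embeddings into $\Qpb$. A continuous representation $\rho:G_F\to GL_n(\Qpb)$ has a multiset $\HT_\tau(\rho)$ of $n$ Hodge--Tate--Sen weights for each $\tau\in\Sigma$. These multisets are defined locally, but the Fontaine--Mazur conjecture predicts global relations among them.

\begin{conj}[Hodge symmetry]\label{conj}
Let $F$ be a CM field with complex conjugation $c$, and let $\rho$ be irreducible and geometric. Then there is an integer $w$ such that $\HT_{\tau c}(\rho)=w-\HT_\tau(\rho)$ for all $\tau\in\Sigma$.
\end{conj}

This is the Galois-theoretic counterpart of Clozel's purity lemma \cite{Cl}; see \cite{Pat} for a systematic discussion. It is open already for $n=2$ and $F$ imaginary quadratic, where it says that the weight is parallel, cf.\ \cite{CM}. Calegari \cite{Ca} used potential automorphy to prove it in that case for ordinary representations with distinct weights, under assumptions on $p$ and on the residual representation.

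We consider representations that move in a family. Let $\bL$ be a $\Qpb$-local system on a smooth geometrically connected variety $X$ over $F$. By Shimizu \cite{Sh}, all its stalks have the same weights, which we denote by $\HT_\tau(\bL)$. If $\bL$ is geometrically irreducible, then by Petrov \cite{Pe} the projectivizations of its stalks are geometric. They are not known to be automorphic or to belong to compatible systems, and they may have repeated weights. Our main application is the following.

\begin{Th}[Theorem \ref{symmetry}]\label{A}
Let $p$ be odd, let $F$ be a CM field, let $\eta$ be the quadratic character of $F/F^+$ and let $\omega$ be the Teichm\"uller character. Assume that the $p$-adic $L$-function of $F^+$ satisfies
\begin{equation}\label{hyp}
L_p(2,\eta\omega^{-1})\neq0.
\end{equation}
Let $\bL$ be a geometrically irreducible $\Qpb$-local system on a smooth geometrically connected variety over $F$.

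(i) The elements of $\HT_\tau(\bL)$ are all equal if and only if those of $\HT_{\tau c}(\bL)$ are all equal.

(ii) If $\bL$ has rank two and integral weights, then there is $w\in\Z$ with $\HT_{\tau c}(\bL)=w-\HT_\tau(\bL)$ for all $\tau$.
\end{Th}

Condition (\ref{hyp}) does not involve $X$ or $\bL$. It holds for $F=\Q(\mu_{p^m})$ when $p$ is regular, and for $F=\Q(i)$ and all primes $5\le p<10^7$ with at most three exceptions (Example \ref{examples}). In general it is a case of Schneider's conjecture \cite{Schn}, which is open, and we have not been able to remove it. We also do not prove Conjecture \ref{conj} for representations that do not move in a family, and in rank greater than two we obtain only (i).

Theorem \ref{A} comes from a statement that needs no hypothesis. For $\tau\in\Sigma$ let $\log_\tau:H^1(F,\Q_p(2))\to\Qpb$ be localization along $\tau$ followed by the inverse of the Bloch--Kato exponential. On classes coming from $K_3(F)$ this is the $p$-adic regulator.

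\begin{Th}[Theorem \ref{reciprocity}]\label{B}
Let $\bL$ be a geometrically irreducible $\Qpb$-local system on a smooth geometrically connected variety over any number field $F$. There are integers $e_\tau\geq0$, with $e_\tau=0$ exactly when the elements of $\HT_\tau(\bL)$ are all equal, such that
$$\sum_{\tau\in\Sigma}e_\tau\log_\tau(\xi)=0\qquad\text{for all }\xi\in H^1(F,\Q_p(2)).$$
\end{Th}

For example, if $p$ is odd and $F$ contains $\mu_p$, then no such local system has unequal weights at exactly one embedding (Corollary \ref{cyclotomic}). Over totally real fields, by contrast, Shimura curves carry local systems of this kind. A consequence for general $F$ is given in Corollary \ref{descent}.

When $X$ is a proper curve, the integers $e_\tau$ are explicit. The Higgs bundle attached to $\bL$ at $\tau$ is the sum of the generalized eigenbundles $H_a$ of its Sen operator, and we take the \emph{Hodge--Tate degree}
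$$e_\tau(\bL)=-\sum_a a\deg H_a .$$
What links these numbers for different $\tau$ is a single global class. Pappas \cite{Pap} attached to a $p$-adic local system on a proper curve over a field $k$ a \emph{volume} in $H^1(k,\Q_p(-1))$, and he expected that over a $p$-adic field it could be calculated by $p$-adic Hodge theory. Write $\exp^*_\tau:H^1(F,\Qpb(-1))\to\Qpb$ for the dual exponential map at $\tau$.

\begin{Th}[Theorem \ref{local}, Corollary \ref{global}]\label{C}
For every $\Qpb$-local system $\bL$ on a smooth proper curve over $F$ and every $\tau\in\Sigma$, the suitably normalized volume satisfies $\exp^*_\tau\Vol(\bL)=e_\tau(\bL)$. These numbers are non-negative integers, and they determine $\Vol(\bL)$.
\end{Th}

The work closest to Theorem \ref{C} is that of Pan and Petrov \cite{PP}, which we know from announcements. They relate the characteristic classes of a $p$-adic local system over a $p$-adic field to its Hodge-theoretic invariants, by means of Chern classes of pro-\'etale vector bundles. The shape of the local formula, and the idea of comparing with the Chern classes of the Hodge--Tate graded pieces, should be credited to them. We need the formula with arbitrary coefficients and separately at each embedding, and we give a complete proof of it in that form.

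Here is an outline of that proof. The volume comes from a class of degree three on $GL_n(\cO_K)$. This class is a primitive of the de Rham Chern character $\ch_2$, and it exists because $GL_n(\cO_K)$ lies in an analytic group that is a finite union of polydiscs. The Sen operator gives a period map from a profinite cover of $X$ to a bundle $Y\to X$ of decorated flag varieties. On $Y$ the Whitney formula provides a second primitive of $\ch_2$, which produces $e_\tau(\bL)$. The two primitives differ by a class in $H^3_{\dR}(Y)$. The image of the period map has profinite fibres over a curve, and this forces every de Rham class of degree three to vanish near it (Lemma \ref{germ}).

\section{Preliminaries on the Sen operator}\label{prelim}

In Sections \ref{prelim}--\ref{formula}, $K\subset\Qpb$ is a finite extension of $\Q_p$, $C$ is the completion of $\Qpb$, $\chi$ is the cyclotomic character and $\Gamma=\Gal(K(\mu_{p^\infty})/K)$. Curves are smooth. We consider local systems $\bL$ of $K$-vector spaces on curves over the same field $K$. By \emph{enlarging $K$} we mean extending both the ground field and the coefficients. The \emph{weights} of $\bL$ are the eigenvalues of the Sen operator on $\bL_x\otimes_KC$ for a $K$-point $x$, normalized so that $\chi$ has weight $1$. On a geometrically connected variety they do not depend on $x$ \cite{Sh}.

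Let $\hO$ be the completed structure sheaf on the v-site. For $a\in K$ and $K$ large enough, $\chi^a=\exp(a\log\chi)$ is a character $\Gamma\to1+\mathfrak m_K$, and $\hO(a)$ denotes the twist of $\hO$ by it.

\begin{pr}\label{flag}
Let $\bL$ be a local system of rank $n$ on a proper geometrically connected curve $X$ over $K$, and put $V=\bL\otimes_K\hO$. After enlarging $K$ there is a vector bundle $H$ of rank $n$ on $X$, with a nilpotent Higgs field $\theta:H\to H\otimes\Omega^1_X$ and an endomorphism $\phi$ with eigenvalues in $K$, such that $\phi\theta=\theta(\phi+1)$ and the following hold. Call a subbundle of $H$ \emph{invariant} if it is preserved by $\theta$ and $\phi$.

(i) Each invariant $H'$ determines a subbundle $V(H')\subset V$ of the same rank. This assignment preserves inclusions and commutes with automorphisms of the pair $(X,\bL)$.

(ii) If $H''\subset H'$ are invariant and $M=H'/H''$ is a line bundle on which $\phi$ acts by $a$, then $V(H')/V(H'')\simeq M\otimes\hO(a)$.

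(iii) Every invariant subbundle is a member of a complete flag of invariant subbundles.
\end{pr}

\begin{proof}
Let $\widehat K_\infty$ be the completion of $K(\mu_{p^\infty})$. By \cite[Theorem 2.1]{LZ}, the $\Q_p$-local system underlying $\bL$ gives a $\Gamma$-equivariant vector bundle $\mathcal H$ on $X_{\widehat K_\infty}$. It has an equivariant nilpotent Higgs field $\mathcal H\to\mathcal H\otimes\Omega^1(-1)$, and there is an isomorphism $\mathcal H\otimes\cO\mathbb C\simeq\bL\otimes_{\Q_p}\cO\mathbb C$ compatible with Higgs fields. Here $\cO\mathbb C$ is the Hodge--Tate period sheaf, which sits in an exact sequence
\begin{equation}\label{OC}
0\to\hO\to\cO\mathbb C\to\cO\mathbb C\otimes\Omega^1(-1)\to0 .
\end{equation}
These objects are modules over $K\otimes_{\Q_p}K$. We pass to the direct summands given by the multiplication map $K\otimes_{\Q_p}K\to K$.

By the decompletion of \cite{Sh}, in the global form \cite[Proposition 3.2]{Pe}, the bundle $\mathcal H$ descends functorially to $K(\mu_{p^\infty})$. The descent carries an endomorphism $\phi$ such that, on each local section, a sufficiently small open subgroup of $\Gamma$ acts by $\exp(\phi\log\chi)$. Choose bases on a finite affinoid cover. After enlarging $K$, the transition matrices, $\theta$ and $\phi$ are defined over $K$, and all of $\Gamma$ acts on the bases by this formula. This defines $H$, which is algebraic by GAGA. The characteristic polynomial of $\phi$ is constant because $X$ is proper, and we may assume that it splits. Equivariance of the Higgs field gives $\phi\theta=\theta(\phi+1)$.

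For an invariant subquotient $H'$ let $V(H')$ be the kernel of the total Higgs field on $H'\otimes\cO\mathbb C$, descended to $X$ by the action of $\Gamma$. If $\theta=0$ on $H'$, then (\ref{OC}) shows that the total Higgs field is surjective, with kernel $H'\otimes\hO$ twisted by $\exp(\phi\log\chi)$. As $\theta$ is nilpotent, it follows by d\'evissage that $V(-)$ is exact and preserves ranks. Also $V(H)=V$ by (\ref{OC}). This proves (i) and (ii).

On the generic fibre of a non-zero invariant subquotient, $\ker\theta$ is non-zero and preserved by $\phi$. The saturation of an eigenline in it is an invariant line subbundle. Now (iii) follows by induction on the rank.
\end{proof}

Restricting a complete flag to a point, we see that the eigenvalues of $\phi$ are the weights of $\bL$. Let $H=\bigoplus H_a$ be the decomposition into generalized eigenbundles. As in \cite[\S4]{Pe}, the relation between $\phi$ and $\theta$ shows that $\theta$ maps $H_a$ to $H_{a+1}\otimes\Omega^1_X$.

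\begin{definition}
The \emph{Hodge--Tate degree} of $\bL$ is $e(\bL)=-\sum_aa\deg H_a$. If $X$ is not geometrically connected, we enlarge $K$ and sum over the components.
\end{definition}

Thus $V$ has a complete flag with graded pieces $M_j\otimes\hO(a_j)$, where the $M_j$ are line bundles on $X$, and
\begin{equation}\label{degree}
e(\bL)=-\sum_{j=1}^na_j\deg M_j .
\end{equation}

The next lemma will dispose of local systems that do not extend to a proper curve.

\begin{lm}\label{cusp}
Let $\bL$ be a local system on a geometrically connected curve $U$ over $K$, with infinite local monodromy at some puncture. Then its weights are not all equal. If the rank is two, they differ by $1$.
\end{lm}

\begin{proof}
We may assume that the puncture is rational, with local parameter $z$. Fix a lattice in $\bL$. Its restriction to $K((z))$ is a representation of $\widehat\Z(1)\rtimes G_K=\pi_1(\mathbb G_{m,K})$, and so defines a local system $\bL_0$ on $\mathbb G_m$. Let $\rho_\infty$ be the stalk of $\bL_0$ at $1$. The local monodromy is quasi-unipotent and infinite, so its logarithm is a non-zero equivariant map $\rho_\infty(1)\to\rho_\infty$. Hence the weights of $\rho_\infty$ have the asserted properties.

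For each $m$, the sheaves $\bL/p^m$ and $\bL_0/p^m$ are isomorphic on the punctured henselization, hence on a small punctured disc. The stalk of $\bL_0/p^m$ at $z=p^k$ is isomorphic to its stalk at $1$ when $k$ is sufficiently divisible. So there are stalks $\rho_m$ of $\bL$ at $K$-points which, in suitable bases, converge uniformly to $\rho_\infty$. Together they form a representation over the Banach algebra of convergent sequences in $K$. Sen theory over this algebra (\cite{Sen}, \cite[\S4.1]{BC}) shows that the Sen polynomials of the $\rho_m$ converge to that of $\rho_\infty$. Therefore $\bL$ and $\rho_\infty$ have the same weights.
\end{proof}

\section{Positivity of the Hodge--Tate degree}

We keep the notation of Proposition \ref{flag}. Fix a geometric point $\bar x$, and let $X_\infty$ be the limit, as a diamond, of all pointed connected finite \'etale covers $X'$ of $X_C$. By the primitive comparison theorem \cite[Theorem 5.1]{Sch}, $H^i(X_\infty,\cO^+/p)$ is almost isomorphic to $\varinjlim H^i(X',\mathbb F_p)\otimes\cO_C/p$. Consequently
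\begin{equation}\label{universal}
H^0(X_\infty,\hO)=C,\qquad H^1(X_\infty,\hO^+)\ \text{is almost zero}.
\end{equation}
On $X_\infty$ the bundle $V$ is the constant bundle $\bL_{\bar x}\otimes_K\hO$.

\begin{lm}\label{semistable}
We have $\deg H=0$, and $\deg H'\le0$ for every invariant $H'\subset H$. If $\deg H'=0$, then $V(H')|_{X_\infty}=W\otimes_C\hO$ for a subspace $W\subset\bL_{\bar x}\otimes_KC$.
\end{lm}

\begin{proof}
Let $k$ be the rank of $H'$ and put $M=\det H'$. By Proposition \ref{flag}, $\det V(H')\simeq M\otimes\hO$ over $X_C$. So on $X_\infty$, for each $m\geq1$, the bundle $M^m\otimes\hO$ is a line subbundle of the constant bundle with fibre $(\bigwedge^k\bL_{\bar x})^{\otimes m}$. By (\ref{universal}), each of its sections is a constant vector. If $\deg M>0$, some $M^m$ has a non-zero section with a zero, which is impossible. Hence $\deg H'\le0$. When $H'=H$, the bundle $M\otimes\hO$ is trivial on $X_\infty$, so the argument also applies to $M^{-1}$ and gives $\deg H=0$.

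Suppose that $\deg M=0$. We recall why a power of $M$ becomes trivial on $X_\infty$, cf.\ \cite{DW}, \cite{He}. Fix a finite affinoid cover of $X$, and consider the line bundles given by $\exp(g_{ij})$, where $(g_{ij})$ is a cocycle with values in $p^3\cO^+$. They form an open subgroup of $\Pic^0_X(K)$, because $H^1(X,\cO)$ is the tangent space of $\Pic^0_X$. The group $\Pic^0_X(K)$ is compact, so this subgroup contains $M^m$ for some $m\geq1$. By (\ref{universal}), the corresponding cocycle dies in $H^1(X_\infty,p^2\hO^+)$. Thus $M^m\otimes\hO$ has a generator on $X_\infty$, and this generator is a constant vector. The map from $X_\infty$ to the Grassmannian defined by $V(H')$ therefore becomes constant after the Pl\"ucker and Veronese embeddings, so it is constant.
\end{proof}

\begin{pr}\label{positivity}
(i) The number $e(\bL)$ is a non-negative integer.

(ii) Suppose that $X$ is the compactification of a finite \'etale Galois cover $U'$ of a curve $U$, and that $\bL|_{U'}$ is the pullback of a geometrically irreducible $\Qpb$-local system on $U$. Then the set of weights has the form $\{a,a+1,\dots,a+m\}$, and $e(\bL)=0$ if and only if $m=0$.
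\end{pr}

\begin{proof}
Divide the set of weights into maximal strings $\{a,a+1,\dots,a+m\}$. The sum of the eigenbundles in a string is an invariant direct summand of $H$. These summands have non-positive degrees adding up to zero, so each has degree zero. The contribution of a string to $e(\bL)$ is therefore
\begin{equation}\label{string}
-\sum_{k=1}^m\deg\,(H_{a+k}\oplus\dots\oplus H_{a+m}).
\end{equation}
Each bundle in this sum is invariant, so (i) follows from Lemma \ref{semistable}.

In the situation of (ii), let $H'$ be an invariant sum of eigenbundles with $\deg H'=0$. It is preserved by $\Gal(U'/U)$. The group $\pi_1(U_C)$ acts on $X_\infty$, compatibly with its action on $\bL_{\bar x}$, and it preserves $V(H')$. It therefore preserves the subspace $W$ of Lemma \ref{semistable}. By irreducibility $H'$ is $0$ or $H$. Hence there is only one string, and every degree in (\ref{string}) is strictly negative.
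\end{proof}

\section{The volume of a local system}

Analytic spaces are taken in the sense of Berkovich. On a smooth analytic space over $K$, or on a simplicial one, let $\Omega^{\geq i}$ be the Hodge filtration of the de Rham complex and put $\Omega^{<2}=[\cO\to\Omega^1]$. We write
$$\delta:H^3(-,\Omega^{<2})\to H^4(-,\Omega^{\geq2})$$
for the boundary map. Its kernel is the image of $H^3_{\dR}$. If a group $\bH$ acts on $W$, then $[W/\bH]$ denotes the simplicial space $\bH^\bullet\times W$, and $B\bH=[\mathrm{pt}/\bH]$. Vector bundles on smooth simplicial schemes have Chern classes in $H^{2i}(-,\Omega^{\geq i})$ satisfying the Whitney formula \cite{Gi}, and we pull these back to analytic spaces.

Call an analytic group \emph{small} if it is a finite disjoint union of open unit polydiscs over $K$. Two examples are
$$\bG=GL_n(\cO_K)\cdot\{g:|g-1|<1\}\subset GL_n^{\an},\qquad\bU=\{u:|u-1|<1\}\subset\mathbb G_m^{\an}.$$

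\begin{lm}\label{small}
If a small group $\bH$ acts on a smooth space $W$, then $H^q_{\dR}([W/\bH])\to H^q_{\dR}(W)$ is injective for all $q$.
\end{lm}

\begin{proof}
Termwise integration preserves convergence on an open disc, so taking the product with an open polydisc does not change de Rham cohomology. The spectral sequence of the simplicial space therefore has $E_2^{k,q}=H^k(\pi_0\bH,H^q_{\dR}(W))$. This vanishes for $k>0$, since $\pi_0\bH$ is finite.
\end{proof}

In particular $\delta$ is bijective on $B\bG$. Let $\widehat c\in H^3(B\bG,\Omega^{<2})$ be the class such that $\delta\widehat c$ is $\ch_2$ of the standard representation. Let $\ell$ be its image under
$$H^3(B\bG,\Omega^{<2})\to H^3(B\bG,\cO)\to H^3_{\cont}(GL_n(\cO_K),K).$$
By uniqueness of $\widehat c$, the class $\ell$ is compatible with enlarging $K$. This is the construction of the $p$-adic Borel regulator as a relative Chern character, cf.\ \cite{HK}, \cite{Ta}.

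\begin{definition}
Let $X$ be a proper curve over a field $k$ of characteristic zero, and let $\bL$ be a $K$-local system of rank $n$ with a chosen lattice. Pulling back $\ell$ along the torsor of bases of the lattice gives $\ell(\bL)\in H^3_{\cont}(X,K)$. The \emph{volume} $\Vol(\bL)\in H^1(k,K(-1))$ is its image under the trace map, multiplied by a universal sign that will be fixed in Theorem \ref{local}.
\end{definition}

Let $\bB=\bB_{\dR}^+/\mathrm{Fil}^2$. On diamonds over $\Spd K$ it is a sheaf of algebras over the sheaf $\underline K$ of continuous $K$-valued functions, and it is an extension of $\hO$ by $\hO(1)$. Since $C(-1)$ has no Galois cohomology, we have
$$H^1(K,\bB(C)(-1))=H^1(K,C)=K\cdot\log\chi .$$
The resulting $K$-linear map $\exp^*:H^1(K,K(-1))\to K$ is the linear extension of Kato's dual exponential map. It is compatible with enlarging $K$.

To compute with it we need the first step of the Poincar\'e lemma of \cite{Sch}, in a form that can be pulled back to any diamond.

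\begin{lm}\label{pullback}
Let $S_\bullet$ be a simplicial smooth space over $K$, and let $f:T_\bullet\to S_\bullet$ be a morphism from a simplicial diamond over $\Spd K$. There are maps $f^*:H^q(S_\bullet,\Omega^{<2})\to H^q(T_\bullet,\bB)$, functorial in $S_\bullet$ and $T_\bullet$, with the following properties.

(i) On $H^q(S_\bullet,\Omega^1[-1])$ they are induced by maps to $H^q(T_\bullet,\hO(1))$ which are linear over $H^*(S_\bullet,\cO)$. Up to a universal sign, these take the Hodge class of a line bundle to the image of its \'etale Chern class.

(ii) Suppose that $f:B\Pi\times\Spd K\to B\bH$ comes from a continuous homomorphism from a profinite group $\Pi$ to $\bH(K)$. Then $f^*$ is the composite
$$H^q(B\bH,\Omega^{<2})\to H^q(B\bH,\cO)\to H^q_{\cont}(\Pi,K)\to H^q(B\Pi\times\Spd K,\bB).$$
\end{lm}

\begin{proof}
Let $S$ be smooth, and let $\Spa(R,R^+)\to S$ be a map from an affinoid perfectoid space which factors through an affinoid. Its continuous $K$-linear lifts to $\bB(R)$ form a torsor under $\Hom(\Omega^1_S,R(1))$. Let $\cP(R)$ be the set of $\bB(R)$-valued functions $h$ on this torsor such that
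$$h(s+v)-h(s)=\langle dh,v\rangle$$
for some $dh\in\Omega^1_S\otimes R$. We obtain a resolution $\bB\to[\cP\xrightarrow{d}\Omega^1_S\otimes\hO]$ on the v-site of $S$, functorial in $S$. A function $g$ on $S$ gives the element $s\mapsto s^*g$ of $\cP$, whose differential is $dg$. So $\Omega^{<2}$ maps to this resolution, and this defines $f^*$.

The functions with values in $R(1)$ give a subcomplex, which is an $\hO$-linear resolution of $\hO(1)$ and receives $\Omega^1[-1]$. Let $g$ be a unit and let $g^\flat$ be a system of $p$-power roots of it in $R$. Then $s\mapsto\log(s^*g/[g^\flat])$ lies in the subcomplex and has differential $d\log g$. Multiplying $g^\flat$ by $\varepsilon\in\Z_p(1)$ changes this function by $-\log[\varepsilon]$. This proves (i).

In (ii), the map $\underline K\to\bB$ gives canonical lifts of the maps $\Pi^k\times\Spd K\to\bH^k$, compatible with the simplicial structure. Evaluation at these lifts is a retraction of the resolution onto $\bB$. Its composite with the map from $\Omega^{<2}$ is the projection to $\cO$, followed by restriction of functions to $\Pi^k$.
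\end{proof}

\section{The volume is the Hodge--Tate degree}\label{formula}

\begin{thm}\label{local}
With a suitable universal sign in the definition of the volume, every $K$-local system $\bL$ on a proper curve $X$ over $K$ satisfies $\exp^*\Vol(\bL)=e(\bL)$.
\end{thm}

We may enlarge $K$ and treat the components of $X$ separately. So assume that $X$ is geometrically connected, and fix a flag in $V$ with graded pieces $M_j\otimes\hO(a_j)$ as in (\ref{degree}).

Let $Y\to X$ be the scheme classifying complete flags in $\cO^n$ together with isomorphisms $M_j\simeq\gr_j$. It is a Zariski locally trivial bundle with fibre $GL_n/N$, where $N$ is a maximal unipotent subgroup. The group $GL_n\times\mathbb G_m^n$ acts on $Y$ over $X$. We normalize the action so that the tautological flag in the standard representation has equivariant graded pieces $M_j\otimes T_j$, where $T_j$ is the $j$-th character of $\mathbb G_m^n$.

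Put $\Pi=GL_n(\cO_K)\times\Gamma$. It maps to $(\bG\times\bU^n)(K)$ by $(g,\gamma)\mapsto(g,(\chi^{a_j}(\gamma))_j)$. Let $\tX\to X$ be the pro-\'etale $\Pi$-torsor obtained from the torsor of bases of the lattice and the cyclotomic tower. Over $\tX$ both $\bL$ and the characters $\chi^{a_j}$ are trivialized, so the flag in $V$ defines a $\Pi$-equivariant map over $X$
$$f:\tX\to Y^{\an}.$$
Let $Z$ be its image in the Berkovich space $Y^{\an}$. It is compact and preserved by $\Pi$.

\begin{lm}\label{germ}
Every class in $H^3_{\dR}(Y^{\an})$ vanishes on some open neighbourhood of $Z$.
\end{lm}

\begin{proof}
Since $Z$ is compact, the colimit of $H^3_{\dR}$ over its neighbourhoods is $H^3(Z,\Omega^\bullet|_Z)$. It suffices to show that $Z$ has cohomological dimension at most $1$, and that the stalks of $\Omega^\bullet$ at points of $Z$ are exact in degrees $q\geq2$.

The fibre of $Z$ over $x\in X^{\an}$ is one orbit of $\Pi$ in a Hausdorff space, so it is profinite. By proper base change, sheaves on $Z$ have no higher direct images on $X^{\an}$. As $X^{\an}$ has topological dimension $1$ \cite[\S3.2]{Be1}, the first assertion follows.

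Let $z\in Z$ lie over $x$, and let $C_x$ be the completed algebraic closure of $\mathcal H(x)$. Because $\tX\to X$ is a limit of finite \'etale maps, $z$ is the image of a $C_x$-point of the fibre $Y_x$. The variety $GL_n/N$ is covered by translates of its big cell, so near $z$ we may identify $Y$ with an open subset of $X\times\mathbb A^r$. Our point is then a vector $b\in C_x^r$.

Let $\alpha$ be a closed $q$-form on a neighbourhood $W$ of $z$, with $q\geq2$. Choose $\rho\in|K^\times|$ such that the closed polydisc of radius $\rho$ about $b$ over $C_x$ maps into $W$. The separable closure of the residue field of $\cO_{X^{\an},x}$ is dense in $C_x$, and its finite subextensions come from \'etale neighbourhoods of $x$ \cite[\S\S2.3, 2.4, 3.4]{Be2}. Hence there are an \'etale neighbourhood $(U',x')$ of $x$ and $b'\in\cO(U')^r$ with $|b'(x')-b|<\rho$.

The family of closed polydiscs of radius $\rho$ about $b'$ is topologically proper over $U'$, and its fibre at $x'$ maps into $W$. After shrinking $U'$, the whole family maps into $W$. Let $D$ be the corresponding family of open polydiscs. By termwise integration, $\alpha|_D$ differs by an exact form from the pullback of a $q$-form on $U'$. The latter is zero, because $U'$ is a curve.

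Finally, $D\to W$ is \'etale and $z$ is in its image. It therefore restricts to a finite \'etale cover of a neighbourhood of $z$. Taking the trace of a primitive of $\alpha|_D$ and dividing by the degree shows that $\alpha$ is exact near $z$.
\end{proof}

\begin{lm}\label{nbhd}
Let $W$ be an open neighbourhood of $Z$. There are a small open subgroup $\bH\subset\bG\times\bU^n$ containing the image of $\Pi$, and an open subset $Y^\circ$ preserved by $\bH$, such that $Z\subset Y^\circ\subset W$.
\end{lm}

\begin{proof}
For $k\geq1$ let $\bD_k\subset\bG\times\bU^n$ be the subgroup defined by $|s-1|\le|p|^k$. It is normalized by $\Pi$, and $\Pi\bD_k$ is a finite union of its cosets. The preimages of $Z$ under the projections $\bD_k\times Y^{\an}\to Y^{\an}$ are compact, and their intersection is $\{1\}\times Z$. So the action maps one of them into $W$. For this $k$ we have $\Pi\bD_k\cdot Z=\bD_k\cdot Z\subset W$.

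Let $Y^\circ$ be the set of points $y$ such that the action sends the whole fibre of $\Pi\bD_k\times Y^{\an}$ over $y$ into $W$. It is open because the projection to $Y^{\an}$ is topologically proper. It is preserved by $\Pi\bD_k$, and $Z\subset Y^\circ\subset W$. Take $\bH=\Pi\cdot\{s:|s-1|<|p|^k\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Put $S=[Y^{\an}/(\bG\times\bU^n)]$, and let $m_j,t_j\in H^2(S,\Omega^{\geq1})$ be the first Chern classes of $M_j$ and $T_j$. We have $m_j^2=0$, because $\Omega^{\geq2}_X=0$. The Whitney formula gives
$$\delta\widehat c=\frac12\sum_j(m_j+t_j)^2=\sum_jt_jm_j+\frac12\sum_jt_j^2\qquad\text{in }H^4(S,\Omega^{\geq2}).$$
The logarithm converges on $\bU$. Hence $t_j$ is the boundary of a class $\lambda_j\in H^1(B\bU^n,\cO)$, which up to sign is the logarithm of the $j$-th coordinate. Multiplication $\cO\otimes\Omega^{\geq1}\to\Omega^1[-1]\subset\Omega^{<2}$ satisfies $\delta(\lambda_jy)=t_jy$ for $y\in H^2(S,\Omega^{\geq1})$. It follows that
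$$\kappa=\widehat c-\sum_j\lambda_jm_j-\frac12\sum_j\lambda_jt_j\in H^3(S,\Omega^{<2})$$
is killed by $\delta$. So $\kappa$ is the image of a class $\widetilde\kappa\in H^3_{\dR}(S)$.

By Lemma \ref{germ}, the restriction of $\widetilde\kappa$ to $Y^{\an}$ vanishes on a neighbourhood $W$ of $Z$. Choose $\bH$ and $Y^\circ$ as in Lemma \ref{nbhd}. By Lemma \ref{small}, $\widetilde\kappa$ vanishes on $[Y^\circ/\bH]$, and hence so does $\kappa$. The map $f$ sends the \v Cech nerve $\Pi^\bullet\times\tX$ of $\tX\to X$ into $[Y^\circ/\bH]$. Therefore
$$f^*\kappa=0\qquad\text{in }H^3(X_v,\bB).$$

We evaluate the three terms with Lemma \ref{pullback}. By (ii), $f^*\widehat c$ is the image of $\ell(\bL)$. Again by (ii), $f^*(\lambda_jt_j)=0$, since this class comes from $B\bU^n$ and has zero image in $H^3(B\bU^n,\cO)$. By (i), $f^*(\lambda_jm_j)$ is the image of $\pm a_j\log\chi\cup c_1(M_j)\in H^3(X_v,\hO(1))$. Thus, with a universal sign,
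\begin{equation}\label{identity}
\ell(\bL)=\pm\sum_ja_j\log\chi\cup c_1(M_j)\qquad\text{in }H^3(X_v,\bB).
\end{equation}

Let $\mathcal F$ be one of the sheaves $\underline K$, $\hO(1)$, $\bB$. The primitive comparison theorem identifies $H^q(X_C,\mathcal F)$ with $H^q(X_C,\Q_p)\otimes\mathcal F(C)$. The Hochschild--Serre spectral sequence therefore gives trace maps $H^3(X_v,\mathcal F)\to H^1(K,\mathcal F(C)(-1))$, compatible with the maps from $\underline K$ and $\hO(1)$ to $\bB$. The trace of the right side of (\ref{identity}) is $\pm\sum_ja_j\deg(M_j)\log\chi$. By (\ref{degree}), this proves the theorem.
\end{proof}

\begin{rem}
For $n\geq2$ the space $H^3_{\cont}(GL_n(\Z_p),\Q_p)$ is a line \cite{La}, so for $\Z_p$-local systems our volume is a constant multiple of the one in \cite{Pap}. The constant is not zero. Indeed, take a Shimura curve for a quaternion division algebra over $\Q$ split at $p$. It carries a geometrically irreducible $\Z_p$-local system of rank two with weights $0$ and $1$. Its sum with a trivial local system has non-zero volume by Proposition \ref{positivity} and Theorem \ref{local}.
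\end{rem}

\section{The reciprocity law and Hodge symmetry}

We return to a number field $F$. Let $\bL$ be a $\Qpb$-local system on a variety $X$ over $F$, and let $\tau\in\Sigma$. Choose a finite extension $K\subset\Qpb$ of $\Q_p$ containing $\tau(F)$ and a field of coefficients for $\bL$. The previous sections apply to $\bL$ on $X\otimes_{F,\tau}K$. Its weights are $\HT_\tau(\bL)$, and when $X$ is a proper curve its Hodge--Tate degree is $e_\tau(\bL)$. Restriction to $G_K$ followed by $\exp^*$ defines $\exp^*_\tau$.

For a place $v\nmid p$ the groups $H^1(F_v,\Q_p(-1))$ and $H^1(F_v,\Q_p(2))$ vanish, so the global classes below are unramified outside $p$. For $v\mid p$ the exponential map $F_v\to H^1(F_v,\Q_p(2))$ is bijective \cite[\S3]{BK}. By \cite[Chapter II, Theorem 1.4.1]{Ka}, the local Tate pairing is given up to a universal sign by
\begin{equation}\label{kato}
\langle x,\exp r\rangle_v=\mathrm{Tr}_{F_v/\Q_p}(\exp^*(x)\,r),\qquad x\in H^1(F_v,\Q_p(-1)),\ r\in F_v.
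\end{equation}

\begin{cor}\label{global}
Let $\bL$ be a $\Qpb$-local system on a proper curve over $F$. Then $\Vol(\bL)$ is the unique class in $H^1(F,\Qpb(-1))$ with $\exp^*_\tau\Vol(\bL)=e_\tau(\bL)$ for all $\tau$. Moreover $e_\tau(\bL)\in\Z_{\geq0}$, and
$$\sum_\tau e_\tau(\bL)\log_\tau(\xi)=0\qquad\text{for all }\xi\in H^1(F,\Q_p(2)).$$
\end{cor}

\begin{proof}
The equalities and the integrality are Theorem \ref{local} and Proposition \ref{positivity}(i). By (\ref{kato}), a class killed by every $\exp^*_\tau$ is locally trivial everywhere. By Poitou--Tate duality, the space of such classes is dual to a subspace of $H^2(\cO_F[1/p],\Qpb(2))$, which vanishes because $K_2(\cO_F[1/p])$ is finite \cite{So}. This gives uniqueness. By (\ref{kato}) again, the last formula says that the local invariants of $\Vol(\bL)\cup\xi$ add up to zero.
\end{proof}

Now let $X$ be any smooth geometrically connected variety over $F$, and let $\bL$ be geometrically irreducible. Let $S(\bL)\subset\Sigma$ be the set of $\tau$ for which the elements of $\HT_\tau(\bL)$ are not all equal.

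\begin{lm}\label{curve}
Either $S(\bL)=\Sigma$, or there is a local system $\bL'$ on a proper curve over $F$ such that $S(\bL)=\{\tau:e_\tau(\bL')>0\}$. If $\bL$ has rank two, its weights at any $\tau$ differ by $0$ or $1$.
\end{lm}

\begin{proof}
We may assume that $\dim X>0$. By the Lefschetz theorem for an affine open subset of $X$, there are a finite extension $F'/F$ and a geometrically connected curve $U\to X_{F'}$ on which $\bL$ remains geometrically irreducible. If $\tau'$ is an embedding of $F'$ extending $\tau$, then $\HT_{\tau'}(\bL|_U)=\HT_\tau(\bL)$. If some local monodromy of $\bL|_U$ is infinite, we conclude by Lemma \ref{cusp}.

Otherwise, after enlarging $F'$, choose a geometrically connected finite \'etale Galois cover $U'\to U$ on which a lattice in $\bL$ is geometrically trivial modulo $p^2$. The local monodromies on $U'$ are finite subgroups of a torsion-free group. Hence $\bL|_{U'}$ extends to a local system $\bL'$ on the compactification of $U'$. We regard this compactification as a curve over $F$, so that $e_\tau(\bL')=\sum_{\tau'|\tau}e_{\tau'}(\bL')$. Both assertions now follow from Proposition \ref{positivity}.
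\end{proof}

\begin{thm}\label{reciprocity}
There is a function $e:\Sigma\to\Z_{\geq0}$ with support $S(\bL)$ such that $\sum_\tau e_\tau\log_\tau(\xi)=0$ for all $\xi\in H^1(F,\Q_p(2))$.
\end{thm}

\begin{proof}
In the second case of Lemma \ref{curve}, apply Corollary \ref{global} to $\bL'$. In the first case take $e_\tau=1$. Then the sum is the logarithm of the corestriction of $\xi$ to $H^1(\Q,\Q_p(2))$, and this group is zero.
\end{proof}

\begin{thm}\label{symmetry}
Let $p$ be odd and let $F$ be a CM field satisfying (\ref{hyp}). Then $e_{\tau c}(\bL')=e_\tau(\bL')$ for every local system $\bL'$ on a proper curve over $F$, and both assertions of Theorem \ref{A} hold.
\end{thm}

\begin{proof}
We first show that $c$ acts trivially on $H^1(F,\Q_p(-1))$. Its $(-1)$-eigenspace is $H^1(F^+,W)$, where $W$ is the character
$$\eta\chi^{-1}=\psi\langle\chi\rangle^{-1},\qquad\psi=\eta\omega^{-1},\quad\langle\chi\rangle=\chi\omega^{-1}.$$
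The character $\psi$ is totally even and has order prime to $p$. Let $k_\infty$ be the cyclotomic $\Z_p$-extension of the field it cuts out. Let $\mathfrak X$ be the Galois group of the maximal abelian pro-$p$ extension of $k_\infty$ unramified outside $p$. Since $W$ is a non-trivial character of $\Gal(k_\infty/F^+)$, restriction embeds $H^1(F^+,W)$ in $\Hom_{\Gal(k_\infty/F^+)}(\mathfrak X,W)$. By the Iwasawa main conjecture, proved by Wiles \cite{Wi}, for $s\neq1$ the character $\psi\langle\chi\rangle^{1-s}$ occurs in $\mathfrak X\otimes\Q_p$ only if $L_p(s,\psi)=0$. Taking $s=2$, we get $H^1(F^+,W)=0$.

By transport of structure, $\exp^*_{\tau c}=\exp^*_\tau\circ\,c$. Corollary \ref{global} now gives $e_{\tau c}(\bL')=e_\tau(\bL')$. By Lemma \ref{curve} the set $S(\bL)$ is preserved by $c$, which is part (i) of Theorem \ref{A}.

For part (ii), Lemma \ref{curve} lets us write $\HT_\tau(\bL)=\{a_\tau,a_\tau+d_\tau\}$ with $d_\tau\in\{0,1\}$. Part (i) says that $d_{\tau c}=d_\tau$. The determinant of a stalk of $\bL$ is a Hodge--Tate character of the Galois group of a finite extension of $F$, so it comes from an algebraic Hecke character. By the purity of such characters, the sum of its weights above $\tau$ and $\tau c$ does not depend on $\tau$. This sum is $2(a_\tau+a_{\tau c}+d_\tau)$. So $w=a_\tau+a_{\tau c}+d_\tau$ is independent of $\tau$, and $w-\HT_\tau(\bL)=\HT_{\tau c}(\bL)$.
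\end{proof}

\begin{example}\label{examples}
We use standard properties of Kubota--Leopoldt $L$-functions, for which see \cite[Chapters 5 and 7]{Wa}.

(a) Let $F=\Q(\mu_{p^m})$ with $p$ odd and regular. The value in (\ref{hyp}) is a product of values $L_p(2,\psi)$ for even Dirichlet characters $\psi$ of $p$-power conductor. These functions have no zeros, so (\ref{hyp}) holds.

(b) Let $F$ be imaginary quadratic and $p\geq5$. Then
$$L_p(2,\eta\omega^{-1})\equiv L_p(3-p,\eta\omega^{-1})=-\bigl(1-\eta(p)p^{p-3}\bigr)\frac{B_{p-2,\eta}}{p-2}\pmod p,$$
so (\ref{hyp}) holds whenever $p\nmid B_{p-2,\eta}$. For $F=\Q(i)$ this says that $p$ does not divide the Euler number $E_{p-3}$. By \cite{Me}, the only primes below $10^7$ with $p\mid E_{p-3}$ are $149$, $241$ and $2946901$.
\end{example}

One of the relevant vanishing statements is available for every odd prime. It gives the following.

\begin{cor}\label{cyclotomic}
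Let $p$ be odd and let $F$ be any number field containing $\mu_p$. If $S(\bL)$ is non-empty, then it contains two embeddings with different restrictions to $\Q(\mu_p)$.
\end{cor}

\begin{proof}
We may assume that we are in the second case of Lemma \ref{curve}. Regard the proper curve as a curve over $\Q(\mu_p)$. If the assertion fails, its Hodge--Tate degrees are non-zero at exactly one embedding of $\Q(\mu_p)$. By Corollary \ref{global}, its volume then has a non-zero component in every eigenspace of $\Gal(\Q(\mu_p)/\Q)$. One of these eigenspaces is $H^1(\Q,\langle\chi\rangle^{-1})\otimes\Qpb$. It vanishes by the restriction argument in the proof of Theorem \ref{symmetry}, because the cyclotomic $\Z_p$-extension of $\Q$ has no non-trivial abelian $p$-extension unramified outside $p$.
\end{proof}

For a general number field, the reciprocity law and the conjectural injectivity of the $p$-adic regulator show that $S(\bL)$ is defined over the maximal totally real subfield $F^+\subset F$.

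\begin{cor}\label{descent}
Let $\tF$ be the Galois closure of $F$ over $\Q$. Assume that for some embedding $\tau_0$ of $\tF$ the map $\log_{\tau_0}:K_3(\tF)\otimes\Q\to\Qpb$ is injective. Then whether $\tau$ lies in $S(\bL)$ depends only on $\tau|_{F^+}$.
\end{cor}

\begin{proof}
We may assume that $\tF$ is not totally real. Put $\Delta=\Gal(\tF/\Q)$, let $c\in\Delta$ be a complex conjugation, and let $N$ be its normal closure. Apply Theorem \ref{reciprocity} over $\tF$. By the assumption, the element $\sum_{g}e_{\tau_0g}\,g\in\Q[\Delta]$ annihilates $K_3(\tF)\otimes\Q$. By Borel \cite{Bo}, $K_3(\tF)\otimes\mathbb R$ is induced from the sign character of $\langle c\rangle$. So it contains every irreducible representation of $\Delta$ that is non-trivial on $N$. It follows that $g\mapsto e_{\tau_0g}$ is constant on cosets of $N$. The support of this function is the preimage of $S(\bL)$, so it is also preserved by right translation by $\Gal(\tF/F)$. These two subgroups generate $\Gal(\tF/F^+)$.
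\end{proof}

\end{document}
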